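\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\begin{center}
{\Large\textbf{Canonical thresholds of smooth Fano hypersurfaces}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract.}
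Let $X$ be an arbitrary smooth hypersurface of degree $n\geq 4$ in $\PP^n$. We prove that the log pair $(X,\frac1mR)$ is canonical for every prime divisor $R\in|-mK_X|$ with $m\geq 2$. Hence the global canonical threshold of $X$ is always attained by a hyperplane section. For $n\geq5$ we also give an optimal bound for the singularities of reduced divisors at points.}

\section{Introduction.}

The ground field is $\mathbb{C}$.

\subsection{Thresholds and main results.}

Let $X$ be a smooth variety and $D$ an effective $\QQ$-divisor on it. A prime divisor $E$ over $X$ has a valuation $v=\operatorname{ord}_E$ and a log discrepancy $A(v)$. Its discrepancy with respect to the log pair $(X,D)$ is $A(v)-1-v(D)$. The pair is log canonical if this number is always at least $-1$, and canonical if it is non-negative for every exceptional $E$.

\begin{definition}
For a smooth Fano variety $X$, the global canonical threshold $\ct(X)$ is the supremum of the numbers $\lambda$ such that $(X,\lambda D)$ is canonical for all effective $\QQ$-divisors $D\equiv-K_X$. Testing only the divisors $D\in|-K_X|$ gives the number $\ct_1(X)$. Replacing ``canonical'' by ``log canonical'' gives $\lct(X)$ and $\lct_1(X)$.
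\end{definition}

From now on $X$ is a smooth hypersurface of degree $n\geq4$ in $\PP^n$, so that $\ct(X)\leq\lct(X)\leq1$. Following Pukhlikov \cite{Pu05}, we call $X$ divisorially canonical if $\ct(X)=1$.

\begin{example}
One always has $\lct(X)\geq\frac{n-1}{n}$ (see \cite{Ch01}, \cite{CP02}). If $n\geq6$ and $X$ is general, then $\ct(X)=1$ by \cite[Theorem~2]{Pu05}.
\end{example}

The two remaining degrees are the subject of the following part of \cite[Conjecture~2]{Pu05}.

\begin{conjecture}\label{conj}
If $n=4$ or $5$ and $X$ is general, then $\ct(X)=1$.
\end{conjecture}

Cheltsov, Park and Won conjectured the weaker equality $\lct(X)=1$. Their main theorem in \cite{CPW} gives $\lct(X)\geq\frac79$ for a general quartic threefold and $\lct(X)\geq\frac56$ for a general quintic fourfold. We know of no published improvement of these bounds. Divisors in $|-2K_X|$ on a general quartic threefold are studied in \cite[Section~8]{ALP}. For smooth quartic surfaces, the analogue of $\lct(X)=\lct_1(X)$ is proved in \cite{ACS}.

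We show that, with no generality condition at all, hyperplane sections are the only source of non-canonical singularities.

\begin{theorem}\label{main}
Let $X$ be a smooth hypersurface of degree $n\geq4$ in $\PP^n$, and let $R\in|-mK_X|$ be a prime divisor with $m\geq2$. Then the log pair $(X,\frac1mR)$ is canonical.
\end{theorem}

Denote by $T_P$ the section of $X$ by its tangent hyperplane at a point $P$.

\begin{corollary}\label{cor:local}
Let $D\equiv-K_X$ be an effective $\QQ$-divisor and let $0<\lambda\leq1$. If $(X,\lambda D)$ is not canonical at $P$, then $T_P\subset\operatorname{Supp}(D)$ and $(X,\lambda T_P)$ is not canonical at $P$. The same holds with ``log canonical'' in place of ``canonical''. In particular,
\[
\ct(X)=\ct_1(X),\qquad \lct(X)=\lct_1(X).
\]
\end{corollary}

\begin{corollary}\label{cor:criterion}
A smooth hypersurface of degree $n\geq4$ in $\PP^n$ is divisorially canonical if and only if all its hyperplane sections have canonical singularities.
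\end{corollary}

A general $X$ satisfies this condition (Proposition~\ref{general}). So Conjecture~\ref{conj} is a special case, and both bounds of \cite{CPW} become $1$. A general member of a mobile linear system does not contain $T_P$. Therefore Corollary~\ref{cor:local}, with the Noether--Fano inequality, also recovers the birational superrigidity of every smooth $X$ (see \cite{IM}, \cite{dF} and the survey \cite{Ko19}).

For $n\geq5$ we prove more.

\begin{theorem}\label{points}
Let $X$ be a smooth hypersurface of degree $n\geq5$ in $\PP^n$, and let $R\in|-mK_X|$ be a reduced divisor with $m\geq2$. Put
\[
\tau_n=\frac{2(n-2)}{n+1}.
\]
Then $(X,\frac{\tau_n}{m}R)$ is log canonical, and every divisor whose center on $X$ is a point has non-negative discrepancy with respect to this pair.
\end{theorem}

\begin{example}
A smooth quartic threefold contains a line. The preimage of a general plane curve of degree $m$ under the projection from this line is a prime divisor of multiplicity $m$ along the line. So the coefficient $\frac1m$ in Theorem~\ref{main} cannot be increased on any quartic.

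The Fermat hypersurface has a point $P$ with $\mult_P(T_P)=n$. Let $R$ be the sum of $T_P$ and another hyperplane section through $P$. The blow up of $P$ has discrepancy $n-2-\frac{\lambda}{2}(n+1)$ for $(X,\frac\lambda2R)$. Thus $\tau_n$ is optimal in the second assertion of Theorem~\ref{points} for every $n\geq 5$, and Theorem~\ref{main} fails for reducible divisors when $n=4$. The optimal constant in the first assertion of Theorem~\ref{points} lies between $2-\frac6{n+1}$ and $2-\frac4{n+1}$. We do not determine it.
\end{example}

On a quartic we start from Kawakita's classification of divisorial contractions \cite{Ka}, as in the approach of Corti \cite{Co00}. We exclude the possible weights by means of the polars of $R$ and the genus of its hyperplane sections. The use of plane sections in Lemma~\ref{small} follows \cite{CPW}.

For $n\geq5$ we follow Zhuang \cite{Zh} (see also \cite{Ko19}), who treats mobile systems by comparing the colength of a multiplier ideal with the number of quadrics. To apply this to a single divisor we need Proposition~\ref{surface}, an analogue on $X$ of the bound for reduced hypersurfaces in projective space from \cite{dFEM03}. We also need a count of monomials, which is carried out in the Appendix.

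\section{Canonical threshold of a Fano hypersurface.}

\subsection{Smooth hypersurface of degree $n$ in $\PP^n$.}

Let $F=0$ be the equation of $X$ and $H=-K_X$ the hyperplane class. The class $H$ generates $\operatorname{Pic}(X)$, and every hyperplane section has isolated singularities. We denote pull-backs of divisor classes by the same letters.

\begin{lemma}\label{curves}
If $R\in|mH|$, then $\mult_C(R)\leq m$ for every irreducible curve $C\subset X$. Hence $(X,\frac1mR)$ is canonical outside a finite set.
\end{lemma}

\begin{proof}
The inequality is \cite[Proposition~5]{Pu02}. A pair on a smooth variety is canonical wherever the multiplicity of the divisor is at most $1$ (see \cite[3.14.1]{Ko97}).
\end{proof}

Let $\Theta$ be an effective $\QQ$-divisor on a smooth projective variety $V$. The multiplier ideal $\JJ(\Theta)$ consists of the functions $f$ with $v(f)>v(\Theta)-A(v)$ for all divisorial valuations $v$. For an ideal $\mathfrak a$, the ideal $\JJ(\Theta\cdot\mathfrak a)$ is defined in the same way, with $v(\Theta)+v(\mathfrak a)$ in place of $v(\Theta)$. Nadel's vanishing theorem \cite[Theorem~9.4.8]{La} gives the following.

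\begin{lemma}\label{nadel}
If $L$ is a Cartier divisor and $L-K_V-\Theta$ is ample, then the map
$H^0(\OO_V(L))\to H^0(\OO_V(L)\otimes\OO_V/\JJ(\Theta))$ is surjective.
\end{lemma}

\begin{proof}[Proof of Corollaries~\ref{cor:local} and~\ref{cor:criterion} from Theorem~\ref{main}]
The divisor $D$ is a convex combination of divisors $\frac1{m_i}R_i$ with $R_i\in|m_iH|$ prime. If $(X,\lambda D)$ is not canonical, or not log canonical, at $P$, then the same is true of some $(X,\frac{\lambda}{m_i}R_i)$. Theorem~\ref{main} forces $m_i=1$. Then $R_i$ must be singular at $P$, so $R_i=T_P$. All four thresholds are at most $1$, so Corollary~\ref{cor:local} follows.

For a hyperplane section $T$, the pair $(X,T)$ is purely log terminal if and only if $T$ is log terminal \cite[Theorem~5.50]{KM}. All the discrepancies involved are integers. Hence $(X,T)$ is canonical if and only if $T$ is canonical, which gives Corollary~\ref{cor:criterion}.
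\end{proof}

The next statement is a variant of the dimension count in \cite[Proposition~2.1.1]{CPW}.

\begin{proposition}\label{general}
If $X$ is general, then all its hyperplane sections are canonical.
\end{proposition}

\begin{proof}
Write the affine equation of $T_P$ at $P$ as $q_2+q_3+\cdots+q_n$, where $q_i$ is a form of degree $i$ in $n-1$ variables. A condition of codimension greater than $n-1=\dim X$ on these forms holds at no point of a general $X$.

The condition $\operatorname{rank}(q_2)\leq1$ has codimension $\frac12(n-1)(n-2)$, which exceeds $n-1$ if $n\geq5$. If $\operatorname{rank}(q_2)\geq2$, then a general surface section of $T_P$ through $P$ has a singularity of type $A_k$. So $T_P$ is canonical at $P$ by inversion of adjunction.

Let $n=4$. The condition $q_2=0$ has codimension $6$. The condition that $q_2$ has rank $1$ and $q_3|_{\ker q_2}$ has a repeated factor has codimension $4$. The remaining points of rank $1$ are of type $D_4$.
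\end{proof}

\subsection{Smooth quartic.}

We prove Theorem~\ref{main} for $n=4$. Suppose that $(X,\frac1mR)$ is not canonical, and let $c<\frac1m$ be the largest number for which $(X,cR)$ is canonical. Extract all exceptional divisors of discrepancy $0$ for $(X,cR)$, and run the minimal model program for the canonical class over $X$ (cf.\ \cite[Proposition~2.10]{Co95}). Its last step is an extremal divisorial contraction $Y\to X$, with $Y$ terminal and $\QQ$-factorial. The exceptional divisor $E$ has discrepancy $0$ for $(X,cR)$. By Lemma~\ref{curves}, it is contracted to a point $P$.

Kawakita's theorem \cite{Ka} says that such a contraction to a smooth point is a weighted blow up. More precisely, there are local parameters $x,y,z$ at $P$ with weights $1,a,b$, where $a\leq b$ are coprime positive integers. Put
\[
v=\operatorname{ord}_E,\qquad r=v(R),\qquad T=T_P.
\]
Since $cr=a+b$, we have
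\begin{equation}\label{NF}
r\geq m(a+b)+1.
\end{equation}

Proper transforms on $Y$ are marked by a bar. We have $H^3=4$ and $E^3=\frac1{ab}$. We will use the following observation several times. If $B\in|kH|$ and $v(B)\geq w\geq0$, then $kH-wE$ is non-negative on the curves in $E$ and on the proper transforms of the curves not contained in $B$.

Let $\varepsilon$ be the largest number such that $H-\varepsilon E$ is nef. The hyperplanes through $P$ show that $\varepsilon\geq1$. If $B\in|kH|$ does not contain $R$, then $\bar R\cdot\bar B\cdot(H-\varepsilon E)\geq0$, that is,
\begin{equation}\label{bezout}
\varepsilon\, r\, v(B)\leq 4mk\,ab.
\end{equation}

\begin{lemma}\label{small}
We have $b\geq3$.
\end{lemma}

\begin{proof}
Note that $v(T)\geq2$. If $a=b=1$, then (\ref{bezout}) with $B=T$ gives $r\leq2m$, against (\ref{NF}).

Let $(a,b)=(1,2)$. Then $r>3m$, and (\ref{bezout}) gives $v(T)=2$. So the equation of $T$ has a nonzero quadratic term in $x,y$. The hyperplane sections with $v\geq2$ form a pencil containing $T$. A general member $S$ is smooth at $P$, with local parameters $x,y$, and $z|_S$ has order at least $2$. Hence $\mult_P(T\cdot S)=2$ and $\mult_P(R\cdot S)\geq r$. Write
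\[
T\cdot S=\sum n_iZ_i,\qquad R\cdot S=\sum k_iZ_i+\Omega,
\]
where the $Z_i$ are the base curves of the pencil and $\Omega$ contains none of them.

We claim that $k_i\leq mn_i$. In the local ring of $X$ along $Z_i$, the base ideal of the pencil has colength $n_i$. So it contains the $n_i$-th power of the maximal ideal. As $S$ is general, $k_i$ is the multiplicity of this base ideal on $R$. Therefore $k_i\leq n_i\mult_{Z_i}(R)\leq mn_i$ by Lemma~\ref{curves}.

No component of $\Omega$ lies in $T$, so $\deg(\Omega)=T\cdot\Omega\geq2\mult_P(\Omega)$. It follows that
\[
2r-4m\leq\sum k_i\big(2\mult_P(Z_i)-\deg(Z_i)\big)\leq\sum k_i\mult_P(Z_i)\leq 2m.
\]
This contradicts $r>3m$.
\end{proof}

\begin{lemma}\label{quadric}
We have $m\geq3$.
\end{lemma}

\begin{proof}
Suppose that $R$ is cut out by a quadratic form $Q$, necessarily of rank at least $3$. We first show that $(X,R)$ is log canonical outside a finite set.

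Let $R$ be singular along an irreducible curve $C$. Along $C$ the gradient of $Q$ is the gradient of $F$ multiplied by a section of $\OO_C(-2)$, so it vanishes. Hence $Q$ has rank $3$ and $C$ is its vertex line. Choose coordinates with $Q=Q(x_0,x_1,x_2)$, and write
\[
F\equiv x_0f_0+x_1f_1+x_2f_2 \mod (x_0,x_1,x_2)^2,
\]
where the $f_i$ are cubic forms on $C$. They have no common zero because $X$ is smooth. At a point $p\in C$, the quadratic part of the equation of $R$ transversal to $C$ is the restriction of $Q$ to $\sum f_i(p)x_i=0$. If it were degenerate for all $p$, the morphism $(f_0:f_1:f_2)$ would map $C$ to the smooth conic dual to $Q$. This is impossible, since $3$ is odd. So $R$ has normal crossings at a general point of $C$.

Thus, for small $\eta>0$, the ideal $J=\JJ((1-\eta)R)$ defines a finite scheme. Its length is at most $h^0(\OO_X(H))=5$ by Lemma~\ref{nadel}. On the other hand, every $f\in J_P$ satisfies $v(f)\geq r-(a+b+1)\geq a+b$. So the monomials
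\[
x^i\ \ (i<a+b),\qquad x^iy\ \ (i<b),\qquad x^iz\ \ (i<a)
\]
are linearly independent modulo $J_P$. There are $2(a+b)\geq8$ of them, a contradiction.
\end{proof}

\begin{lemma}\label{genuslemma}
We have $a\geq2$ and
\begin{equation}\label{genus}
r(r-a-b+1)\leq(4m^2+2)ab.
\end{equation}
\end{lemma}

\begin{proof}
All lines on $X$ through $P$ lie in $T$, so $R$ is not a cone with vertex $P$. Let $S$ be a general hyperplane section through $P$. By Bertini's theorems, $S$ is a smooth K3 surface and the curve $\Gamma=R|_S$ is irreducible and reduced.

The functions $y,z$ are local parameters on $S$. Give them the weights $a,b$. Then $x|_S$ has weight at least $1$, so the equation of $\Gamma$ has weight $r'\geq r$. Let $S'\to S$ be the corresponding weighted blow up and $\Gamma'$ the proper transform of $\Gamma$. Adjunction on the normal surface $S'$ gives
\[
-2\leq(K_{S'}+\Gamma')\cdot\Gamma'=4m^2-\frac{r'(r'-a-b+1)}{ab}.
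\]
This implies (\ref{genus}).

If $a=1$, then (\ref{NF}), $b\geq3$ and $m\geq3$ give
\[
\frac{r(r-b)}{b}>m(m-1)b+(m+1)(2m-1)\geq5m^2-2m-1\geq4m^2+2,
\]
against (\ref{genus}).
\end{proof}

\begin{lemma}\label{seshadri}
We have $\varepsilon<2$.
\end{lemma}

\begin{proof}
The operators $\frac{\partial F}{\partial x_i}\frac{\partial}{\partial x_j}-\frac{\partial F}{\partial x_j}\frac{\partial}{\partial x_i}$ are vector fields on the affine cone over $X$. They span its tangent space at every point other than the vertex. Each of them raises the degree of a form by $2$ and lowers $v$ by at most $b$. Let $R$ have multiplicity $k$ along a subvariety $Z$. Applying $k$ suitable operators to the equation of $R$, we obtain a divisor
\[
B\in|(m+2k)H|\quad\text{with}\quad Z\not\subset B\quad\text{and}\quad v(B)\geq r-kb.
\]
If $Z$ is a curve, then $k\leq m$, so $3mH-(r-mb)E$ is non-negative on $\bar Z$. Hence $\varepsilon>\frac a3$. If $Z=R$, then $k=1$, and (\ref{bezout}) gives
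\[
\varepsilon\, r(r-b)\leq4m(m+2)ab.
\]
It is therefore enough to show that $r(r-b)>2m(m+2)ab$.

If $m\geq4$, this follows from $4a^2+3b^2>5ab$, because
\[
r(r-b)>m\big(ma^2+(2m-1)ab+(m-1)b^2\big).
\]
If $m=3$, then
\[
r(r-b)\geq(3a+3b+1)(3a+2b+1)>30ab+6\Big(b-\frac{5a}{4}\Big)^2+6a-\frac{3a^2}{8}.
\]
The right-hand side exceeds $29ab$. So $\frac a3<\varepsilon<\frac{60}{29}$, and $a\leq6$. But then the right-hand side exceeds $30ab$.
\end{proof}

Since $a\geq2$, the linear forms with $v\geq2$ cut out the line $L\subset\PP^4$ tangent to the $x$-axis at $P$. The class $H-2E$ is not nef, so $L\subset X$ and
\[
e:=E\cdot\bar L>\frac12.
\]
The function $x$ is a local parameter on $L$. Let $i\geq2$ and $j\geq2$ be the orders, possibly infinite, of $y|_L$ and $z|_L$ at $P$. Then
\[
e=\min\Big\{1,\frac ia,\frac jb\Big\}.
\]

Now let $S$ be a general hyperplane section containing $L$. The hyperplanes tangent to $X$ at points of $L$ form a curve in the net of hyperplanes through $L$. So $S$ is a smooth K3 surface, and $L^2=-2$ on it. Write $R|_S=kL+\Omega$ with $L\not\subset\operatorname{Supp}(\Omega)$. The surface $S$ contains no component of $R\cap T$ other than $L$. Hence no component of $\Omega$ lies in $T$.

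\begin{lemma}\label{line}
We have $e(r-kb)\leq m+2k$ and $r-kb\leq3b(m-k)$.
\end{lemma}

\begin{proof}
Choose local parameters $x,u$ on $S$ with $L=\{u=0\}$, and give them the weights $1$ and $eb>1$. The restrictions of $x,y,z$ to $S$ have weights at least $e,ea,eb$, respectively. So the equation of $R|_S$ has weight at least $er$, and that of $\Omega$ has weight at least $e(r-kb)$. Therefore
\[
m+2k=\Omega\cdot L\geq e(r-kb),\qquad \mult_P(\Omega)\geq\frac{r-kb}{b}.
\]
The curve $T|_S-L$ passes through $P$ and has no common component with $\Omega$. So $\mult_P(\Omega)\leq\Omega\cdot(H-L)=3(m-k)$.
\end{proof}

The second inequality of the lemma and (\ref{NF}) give $k<m-\frac{am}{2b}$. Hence $r-kb>\frac32am$ and $m+2k<3m-\frac{am}{b}$. The first inequality now yields
\[
\frac12<e<\frac2a-\frac{2}{3b}.
\]
Thus $a\leq3$ and $e=\frac jb$. If $a=3$, then $2j\geq b+1$ and $3j\leq2b-3$. This forces $b\geq9$, and so $b\geq10$ by coprimality. If $a=2$, then $b$ is odd. Consequently, either $b\geq\frac{10}{3}a$, or $(a,b)$ is $(2,5)$ or $(2,3)$.

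\medskip
\textbf{CASE A.} $(a,b)\neq(2,3)$ and $m=3$.

Here $k\leq2$, so Lemma~\ref{line} gives $\frac12<e\leq\frac{7}{3a+b+1}$. This leaves only $(a,b)=(2,5)$ with $\frac12<\frac j5\leq\frac7{12}$. There is no such integer $j$.

\medskip
\textbf{CASE B.} $(a,b)\neq(2,3)$ and $m\geq4$.

If $b\geq\frac{10}3a$, then
\[
r(r-a-b+1)>m(m-1)(a+b)^2\geq\frac{169}{30}m(m-1)ab>(4m^2+2)ab.
\]
If $(a,b)=(2,5)$, then $r(r-6)\geq(7m+1)(7m-5)>10(4m^2+2)$. Both inequalities contradict (\ref{genus}).

\medskip
\textbf{CASE C.} $(a,b)=(2,3)$.

Here $e=\frac23$. The ideal $I_L$ of $L$ has $v(I_L)\geq2$, so $v(S)\geq2$. The surface $T$ contains $L$ and is singular at $P$. So its equation lies in $\mm_PI_L$, and $v(T)\geq3$. Hence $H-3E$ is non-negative on the effective cycle $\bar R\cdot\bar S-k\bar L$. Since $(H-3E)\cdot\bar L=-1$, we get
\[
-k\leq\bar R\cdot\bar S\cdot(H-3E)=4m-\frac{r\,v(S)}{2}\leq4m-r.
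\]
So $r\leq4m+k\leq5m$, against (\ref{NF}).

\medskip
All cases are excluded, and Theorem~\ref{main} holds for $n=4$.

\subsection{Reduced divisors along surfaces.}

In the rest of the section we assume that $n\geq5$ and that $R\in|mH|$ is reduced, with $m\geq2$. Put $\Delta=\frac1mR$.

\begin{proposition}\label{surface}
The log pair $(X,2\Delta)$ is log canonical outside a closed subset of dimension at most one.
\end{proposition}

Suppose that $(X,2\Delta)$ is not log canonical along an irreducible surface $Z_0$. Let $Z\to Z_0$ be a projective resolution. The class $H$ is nef and big on $Z$. We will construct a vector bundle on $Z$ that has a nowhere vanishing section and is too positive to have one.

Let $U\subset\mathbb{C}^{n+1}$ be a general subspace of dimension $3$, and let $\Pi\subset\PP^n$ be the corresponding plane. Then the following hold:
\begin{itemize}
\item $\Pi\cap Z_0=\varnothing$, because $n\geq5$;
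\item $dF_z|_U\neq0$ for every $z\in Z_0$, because the partial derivatives of $F$ have no common zero and $\dim Z_0<3$;
\item for general $z\in Z_0$, the surface $S_z=X\cap\langle z,\Pi\rangle$ is smooth and $R|_{S_z}$ is reduced, by Bertini's theorem.
\end{itemize}

Let $p\colon\mathcal P\to Z$ be the bundle of lines in $\OO_Z(-H)\oplus(U\otimes\OO_Z)$. Its fibers are the spaces $\langle z,\Pi\rangle$. Let $\xi$ be the pull-back of the hyperplane class under $\mathcal P\to\PP^n$. On $\mathcal P$ the letter $H$ denotes the class pulled back from $Z$. Then
\[
K_{\mathcal P/Z}=-4\xi+H,\qquad \Pi_Z:=\Pi\times Z\sim\xi-H.
\]
The points $z\in\langle z,\Pi\rangle$ form a section disjoint from $\Pi_Z$. Its ideal $I$ is generated by the sections $U^*$ of $\OO(\xi)$. The surfaces $S_z$ form a divisor $\mathcal S\in|n\xi|$ that contains no fiber of $p$. By adjunction,
\begin{equation}\label{push}
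p_*\big(\omega_{\mathcal S/Z}(3\xi)\big)=p_*\OO_{\mathcal P}\big((n-1)\xi+H\big)=\bigoplus_{i=0}^{n-1}\operatorname{Sym}^iU^*\otimes\OO_Z\big((n-i)H\big).
\end{equation}
We regard $U^*$ as the space of linear functions on the affine space $\langle z,\Pi\rangle\setminus\Pi$ with origin $z$. The projection of (\ref{push}) to the summand $U^*\otimes\OO_Z((n-1)H)$ then takes the linear part of a polynomial at $z$. The form $dF|_U$ is a nowhere vanishing section of this summand.

Let $t$ be the log canonical threshold of $\Delta|_{S_z}$ at $z$, for general $z$. Thresholds do not increase under restriction, so $t<2$. The coefficients of $t\Delta|_{S_z}$ are smaller than $1$. Hence $(S_z,t\Delta|_{S_z})$ is Kawamata log terminal in a punctured neighborhood of $z$. At $z$ it is log canonical, and some divisor over $z$ has discrepancy $-1$. It follows from the definition of multiplier ideals that
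\begin{equation}\label{sandwich}
\mm_z^2\subset\JJ(t\Delta|_{S_z}\cdot\mm_z)_z\subsetneq\mm_z,
\end{equation}
where $\mm_z$ is the maximal ideal of $z$ on $S_z$.

Let $G_z\subset U^*$ consist of the linear functions whose restrictions to $S_z$ lie in the middle ideal of (\ref{sandwich}). Then $dF_z|_U\in G_z$ and $G_z\neq U^*$. Multiplier ideals commute with restriction to general fibers \cite[Theorem~9.5.35]{La}. So the spaces $G_z$ are the general fibers of a saturated subsheaf
\[
\mathcal G\subset U^*\otimes\OO_Z\big((n-1)H\big).
\]
This sheaf is reflexive, hence locally free. It has rank $1$ or $2$, and $dF|_U$ is a nowhere vanishing section of it.

Fix a rational number $\delta$ with $0<\delta<2-t$. The next lemma is a form of the Fujita--Kawamata semipositivity of direct images, which we derive from vanishing in the usual way.

\begin{lemma}\label{positive}
If $L$ is a divisor on $Z$ and there is a nonzero map $\mathcal G\to\OO_Z(L)$, then $L-\delta H$ is pseudo-effective.
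\end{lemma}

\begin{proof}
Otherwise $(L-\delta H)\cdot C<0$ for a general curve $C$ in some very ample linear system. The curve $C$ is smooth, $\mathcal G$ is a subbundle along $C$, and the map $\mathcal G|_C\to\OO_C(L)$ is nonzero.

Put $\Theta=t\Delta+\delta\Pi_Z$ on $\mathcal S$, where $\Delta$ is pulled back from $X$. Let $\mathcal S_C$ be the part of $\mathcal S$ over $C$. It is an integral threefold. Take a log resolution $W\to\mathcal S_C$ of $\Theta$ and $I$, write $I\OO_W=\OO_W(-\Gamma)$, and let $f\colon W\to C$ be the projection. We have
\[
3\xi-\Gamma-\Theta-L\equiv(\xi-\Gamma)+(2-t-\delta)\xi+(\delta H-L).
\]
The three summands are nef on $W$. The middle one is big, since $\xi^3=n\,H\cdot C>0$. Put
\[
\mathcal E=f_*\OO_W\big(K_{W/C}+3\xi-\Gamma-\lfloor\Theta\rfloor\big).
\]
The Kawamata--Viehweg vanishing theorem and the Leray spectral sequence give $H^1(C,\mathcal E(K_C-L))=0$. By Serre duality,
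\begin{equation}\label{hom}
\operatorname{Hom}\big(\mathcal E,\OO_C(L)\big)=0.
\end{equation}

The trace map embeds $\mathcal E$ in the restriction of (\ref{push}) to $C$. Let $z\in C$ be general and put $\Theta_z=\Theta|_{S_z}$. The fiber of $\mathcal E$ at $z$ is the space of forms of degree $n-1$ on $S_z$ that lie in $\JJ(\Theta_z\cdot\mm_z)$. By (\ref{sandwich}), their linear parts lie in $G_z$. We thus obtain a map $\mathcal E\to\mathcal G|_C$.

This map is surjective at $z$. Indeed, $z$ is an isolated point of the scheme defined by $\JJ(\Theta_z)$. We have $K_{S_z}=(n-4)\xi$ and $\Theta_z\equiv(t+\delta)\xi$ with $t+\delta<2$. So Lemma~\ref{nadel} gives a form $s$ of degree $n-2$ with $s(z)=1$ that lies in $\JJ(\Theta_z)$ at all other points. For $\ell\in G_z$, the form $\ell s$ lies in $\JJ(\Theta_z\cdot\mm_z)$ and has linear part $\ell$.

Hence the composition $\mathcal E\to\mathcal G|_C\to\OO_C(L)$ is nonzero, against (\ref{hom}).
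\end{proof}

\begin{proof}[Proof of Proposition~\ref{surface}]
If $\mathcal G$ has rank $1$, then $\mathcal G\cong\OO_Z$, which contradicts Lemma~\ref{positive}. So there is an exact sequence
\[
0\to\OO_Z\to\mathcal G\to\OO_Z(B)\to0,
\]
and $B$ is big by the same lemma. Let $B=M+N$ be its Zariski decomposition: $M$ is nef and big, $N$ is effective, and $M\cdot N=0$.

On a smooth surface one has $H^1(\OO(-\lceil M\rceil))=0$ for every nef and big $\QQ$-divisor $M$, with no condition on its fractional part \cite[Theorem~5.1]{Sa}. Since $\lceil M\rceil=B-\lfloor N\rfloor$, we get
\[
\operatorname{Ext}^1\big(\OO_Z(B),\OO_Z(\lfloor N\rfloor)\big)=0.
\]
So the inclusion $\OO_Z\to\OO_Z(\lfloor N\rfloor)$ extends to $\mathcal G$. By Lemma~\ref{positive}, the divisor $\lfloor N\rfloor-\delta H$ is pseudo-effective. But its intersection with the nef divisor $M$ is $-\delta H\cdot M<0$, a contradiction.
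\end{proof}

\subsection{Smooth quintic and higher degrees.}

\begin{lemma}\label{count}
Let $d\geq3$. Give the variables $x_1,\dots,x_d$ weights $0<w_1\leq\cdots\leq w_d$ with $\sum w_i\leq d$. Then at least $\binom{d+3}{2}$ monomials other than $x_1^4$ have weight at most $3$.
\end{lemma}

The proof is given in the Appendix.

\begin{proof}[Proof of Theorem~\ref{points}]
Let $P\in X$, and let $V$ be a general hyperplane section through $P$. It is smooth of dimension $d=n-2\geq3$, and $K_V=0$. It is enough to show that $(V,\tau_n\Delta|_V)$ is log canonical at $P$. Indeed, $(X,V+\tau_n\Delta)$ is then log canonical at $P$ by inversion of adjunction, and $v(V)\geq1$ for every divisor with center $P$.

Suppose that $\tau_nv(\Delta|_V)>A(v)$ for a divisor over $V$ whose center contains $P$. By Proposition~\ref{surface} and Bertini's theorem, $(V,2\Delta|_V)$ is log canonical outside a finite set. So the center of $v$ is $P$, and for small $\eta>0$ the ideal $\JJ((2-\eta)\Delta|_V)$ defines a finite scheme. Let $J$ be its stalk at $P$. By Lemma~\ref{nadel}, the map
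\begin{equation}\label{quadrics}
H^0(\OO_V(2H))\to\OO_{V,P}/J
\end{equation}
is surjective. Its source has dimension $\binom{d+3}{2}$. For small $\eta$ we also have
\[
v(J)>(2-\eta)v(\Delta|_V)-A(v)>\Big(\frac{2}{\tau_n}-1\Big)A(v)=\frac3dA(v).
\]
So the log canonical threshold of $J$ is smaller than $\frac d3$.

As in \cite{dFEM04}, we degenerate $J$ to a monomial ideal. First pass to the ideal of lowest-degree forms of $J$, and then to an initial ideal $\mathfrak b$ of that homogeneous ideal. The ideals $J$ and $\mathfrak b$ have the same local Hilbert function. By semicontinuity, the threshold of $\mathfrak b$ is smaller than $\frac d3$. By \cite{Ho}, this means that the point $(\frac3d,\dots,\frac3d)$ lies outside the Newton polyhedron of $\mathfrak b$. Hence there are positive weights with sum $d$ for which every monomial in $\mathfrak b$ has weight greater than $3$. Number the variables so that the weights increase.

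The monomials counted in Lemma~\ref{count} lie outside $\mathfrak b$. Therefore (\ref{quadrics}) is bijective, and every other monomial lies in $\mathfrak b$. In particular $x_1^4\in\mathfrak b$, so $4w_1>3$. Then no monomial of degree $4$ is counted, and all of them lie in $\mathfrak b$. Comparing Hilbert functions, we get $\mm_P^4\subset J$. So the square of the equation of the tangent hyperplane to $V$ at $P$ is a nonzero element of the kernel of (\ref{quadrics}). This is a contradiction.
\end{proof}

For $n\geq5$ we have $\tau_n\geq1$. So Theorem~\ref{points} and Lemma~\ref{curves} show that $(X,\frac1mR)$ is canonical. This completes the proof of Theorem~\ref{main}.

\section*{Appendix.}

We prove Lemma~\ref{count} by induction on $d$. Increasing all weights proportionally, we may assume that $\sum w_i=d$.

Let $d=3$. The fourteen monomials
\[
1,\ x_1,\ x_2,\ x_3,\ x_1^2,\ x_1x_2,\ x_1x_3,\ x_2^2,\ x_2x_3,
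\]
\[
x_1^3,\ x_1^2x_2,\ x_1^2x_3,\ x_1x_2^2,\ x_1x_2x_3 \tag{$*$}
\]
have weight at most $w_1+w_2+w_3=3$. A fifteenth is $x_3^2$ if $w_3\leq w_1+w_2$, and $x_1^3x_2$ otherwise. Now let $d\geq4$.

\medskip
\textbf{CASE 1.} There is $j\geq2$ with $1\leq w_j\leq2-w_1$.

By induction, at least $\binom{d+2}{2}$ of the required monomials do not involve $x_j$. For each $i$, the number of integers $k\geq0$ with $w_i+kw_1\leq1+w_1$ is greater than $(1+w_1-w_i)/w_1$. These fractions add up to $d$. So at least $d+1$ monomials $x_ix_1^k$ have weight at most $1+w_1$. Their products with $x_j$, together with $x_j$ itself, give $d+2$ further monomials of weight at most $3$. Finally, $\binom{d+2}{2}+d+2=\binom{d+3}{2}$.

\medskip
\textbf{CASE 2.} There is no such $j$.

Call a variable light if its weight is smaller than $1$, and heavy otherwise. Let there be $p$ light and $h$ heavy variables. We have $w_1<1$, and every heavy weight exceeds $2-w_1$. So $p+h>pw_1+h(2-w_1)$, which gives $h\leq p-1$ and $p\geq3$.

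Let $g$ be the number of weights greater than $2$. We count the monomials of degree at most $3$ in the light variables. We also count the products of a heavy variable of weight at most $2$ with $1$ or with a light variable. The difference between their total number and the required one is
\[
\binom{p+3}{3}+(h-g)(p+1)-\binom{p+h+3}{2}
=\frac{p-2}{3}\binom{p+3}{2}-\frac{h(h+3)}{2}-g(p+1).
\]
Since $h\leq p-1$, this is at least
\[
\sigma=(p+1)\left(\frac{(p+2)(p-3)}{6}-g\right).
\]

Suppose that $w_1+w_2+w_3>2$. Then the light weights have average greater than $\frac23$. Hence
\[
g\leq\sum_{i>p}(w_i-1)=\sum_{i\leq p}(1-w_i)<\frac p3.
\]
So $g=0$ if $p=3$, and $g\leq1$ if $p=4$. For $p\geq5$ we have $\frac p3\leq\frac16(p+2)(p-3)$. In each case $\sigma\geq0$.

Suppose that $w_1+w_2+w_3\leq2$. From $g\leq p-1$ we get $\sigma\geq\frac16p(p+1)(p-7)$. So $\sigma\geq-8$ if $p=3$, and $\sigma\geq-10$ if $p\geq4$. The product of a cubic monomial in $(*)$ with a light variable has weight at most $3$, and it has not yet been counted. There are $8+5(p-3)$ distinct such products other than $x_1^4$. They make up the deficit, and the lemma is proved. \qed

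\end{document}
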